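\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\hh}{\hat h}
\newcommand{\ve}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof.\ }}
\newcommand{\epf}{\hfill$\square$\par\medskip}

\begin{document}

\title{The Lang--Silverman inequality\\ outside a sparse set of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a point with Zariski dense multiples on a polarized abelian variety $A$, all defined over a number field of bounded degree. The Lang--Silverman conjecture bounds the canonical height of $P$ from below by a constant times the Faltings height of $A$. In every dimension, and uniformly in the polarization, we prove that at most $(2T)^C\exp(C\ve^\kappa T)$ such pairs have $h(A)\le T$ and $\hh(P)\le\ve T$. Hence, for each $\delta>0$, the conjectured inequality holds with a constant polynomial in $\delta$, apart from $O(H^\delta)$ exceptions of exponential height at most $H$. We also prove the density one form of the conjecture, with a power saving, for every family without fixed part over an open subset of an affine space.
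\end{abstract}

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geq1$ over a number field $K$ and let $\lambda$ be a polarization of $A$. Denote by $\hh_\lambda$ the absolute N\'eron--Tate height of a symmetric ample line bundle inducing $\lambda$, by $h(A/K)$ the Faltings height, and by $h(A)\le h(A/K)$ the stable Faltings height. Call a point $P\in A(K)$ \emph{generating} if $\Z P$ is Zariski dense in $A$. The conjecture of Lang \cite{La78} and Silverman \cite{Si84} (see also \cite{Pa}) asserts that
\begin{equation}\label{LS}
\hh_\lambda(P)\ge c\,\max\{1,h(A/K)\}
\end{equation}
for every generating point, where $c>0$ depends only on $g$ and $K$. It is open for every $g$.

Our goal is to bound the number of exceptions. For $T\ge1$ and $0\le\ve\le1$ let $\mathcal N_{g,d}(T,\ve)$ be the number of $\Qb$-isomorphism classes of triples $(A,\lambda,P)$ such that $\dim A=g$, the triple is defined over some number field of degree at most $d$, the point $P$ is generating, and
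$$
h(A)\le T,\qquad \hh_\lambda(P)\le\ve T .
$$
The degree of $\lambda$ is not restricted.

\medskip

{\bf Main Theorem.} {\it There are constants $C\geq1$ and $\kappa>0$, depending only on $g$ and $d$, such that for all $T\ge1$ and $0\le\ve\le1$}
\begin{equation}\label{main}
\mathcal N_{g,d}(T,\ve)\le(2T)^C\exp\left(C\ve^\kappa T\right).
\end{equation}

For comparison, the number of hyperelliptic Jacobians over $\Q$ of dimension $g$ with $h(A)\le T$ already grows exponentially in $T$.

The theorem comes from a description of the small points in an arbitrary family. Let $\pi:\cA\to S$ be an abelian scheme over a quasi-projective variety. An irreducible closed subvariety $Z\subset\cA_{\Qb}$ with function field $F=\Qb(Z)$ determines, by pull-back, an abelian variety $A_Z$ over $F$ and a tautological point $P_Z\in A_Z(F)$.

\medskip

{\bf Definition.} {\it The subvariety $Z$ is \emph{stationary} if $kP_Z=\tau(P_0)$ for some integer $k\ge1$, some abelian variety $A_0$ over $\Qb$, some point $P_0\in A_0(\Qb)$ and some homomorphism $\tau:A_0\to A_Z$ defined over $\overline F$.}

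\medskip

In particular every point is stationary. Fix immersions of $\cA$ and $S$ into projective spaces. They define degrees of subvarieties and absolute logarithmic heights $h$ of points.

\medskip

{\bf Main Lemma.} {\it Let $\cA\to S$ be an abelian scheme over $\Q$ of relative dimension $g$ with a polarization $\lambda$, and let $N=\dim\cA$. For $d\ge1$ put
$$
\kappa=\frac1{4dN(dN+1)(2dg+1)} .
$$
There is a constant $C$ such that, for all $T\ge1$ and $0\le\ve\le1$, the points $y\in\cA(\Qb)$ with
\begin{equation}\label{small}
[\Q(y):\Q]\le d,\qquad h(\pi(y))\le T,\qquad \hh_\lambda(y)\le\ve T
\end{equation}
lie in a union of stationary subvarieties whose degrees have sum at most $(2T)^C\exp(C\ve^\kappa T)$.}

\begin{cor}\label{cor1}
Consider the triples $(A,\lambda,P)$ of dimension $g$ over fields $K$ of degree at most $d$, with $P$ generating and $h(A/K)\le T$, where $T\geq 1$. Let $C,\kappa$ be as in the Main Theorem.

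1) For $0<\delta\le1$ the inequality \eqref{LS} holds with $c=(\delta/2C)^{1/\kappa}$ outside $O_{g,d,\delta}(e^{\delta T})$ isomorphism classes of triples.

2) For $0<\eta\le1$ the inequality $\hh_\lambda(P)\ge\max\{1,h(A/K)\}^{1-\eta}$ holds outside at most $(2T)^C\exp(CT^{1-\kappa\eta})$ isomorphism classes of triples.

If $K$ is fixed, the same bounds hold for $K$-isomorphism classes.
\end{cor}

In a family one can treat all points of infinite order.

\begin{cor}\label{cor2}
Let $\cA$ be a polarized abelian scheme over a non-empty open set $U\subset\mathbb A^r_\Q$. Assume that it has no fixed part, that is, its geometric generic fibre receives no non-zero homomorphism from an abelian variety defined over $\Qb$. For every $d$ there are $C,\kappa>0$ with the following property. For $X\ge3$ and $0<\ve\le1$, all but at most
$$
(2\log X)^C\,X^{\,r-1+C\ve^\kappa}
$$
points $t\in U(\Q)\cap\Z^r\cap[-X,X]^r$ satisfy $\hh_\lambda(P)>\ve\log X$ for every non-torsion point $P\in\cA_t(\Qb)$ of degree at most $d$.
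\end{cor}

Since $h(\cA_t)=O(\log X)$, a small fixed $\ve$ gives the Lang--Silverman inequality (with the stable height) for a set of parameters of density one. We stress that the conjecture itself is not proved here: the constant in Corollary \ref{cor1} tends to zero with $\delta$.

For $g=1$ Hindry and Silverman \cite{HS} proved \eqref{LS} with a constant depending on the Szpiro ratio. For general $g$ the unconditional bounds valid for all $A$ decrease as $h(A)$ grows \cite{Da,GR}, although David's theorem yields \eqref{LS} for certain special families. Over function fields of characteristic zero the conjecture was proved by Looper and Yap \cite{LY}. Gao and Gu \cite{GG} gave explicit bounds in that setting and deduced the number field case from a conjecture of Szpiro type. Density one statements over $\Q$ were obtained by Le Boudec \cite{LB} for elliptic curves and by Laga and Thorne \cite{LT} for Jacobians of odd hyperelliptic curves. Their constants are explicit and much better than ours, but their methods depend on the equations of these particular families. We have not found in the literature a density one statement for general families, or a bound $O(H^\delta)$ for the exceptions when $g\ge2$.

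The proof combines two ideas. First, if $y$ satisfies \eqref{small}, then all its multiples $jy$ with $j\le\ve^{-1/2}$ have height $O(T)$. On a subvariety where one of the maps $y\mapsto jy$ has large degree, the determinant method of Bombieri--Pila and Heath-Brown \cite{BP,HB} confines such points to a divisor of small degree. The plan of forcing large degrees and then iterating the determinant method is due to Ellenberg, Lawrence and Venkatesh \cite{ELV} (see also \cite{BM}), who obtained large degrees from \'etale covers. Second, one has to show that large degree appears, for a \emph{polynomially} bounded $j$, on every non-stationary subvariety. Small degree is detected by a Wronskian, as for the extactic curves of \cite{Pe}. All derivatives of the coordinates of $jP_Z$ are values of algebraic functions on a group of dimension only $2g+1$, so a zero estimate in the style of \cite{MW} applies. This use of the universal vector extension comes from the differential algebraic method of Manin and Buium, see \cite{Bu,HP} and, for a recent application to torsion points, \cite{DA}.

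\section{Constructions and proofs}

The letter $C$ denotes a positive constant which may change from line to line. It depends only on the abelian scheme, the chosen maps to projective spaces, and $d$.

The degree of a locally closed subset of a projective space is the sum of the degrees of the closures of its irreducible components. We use the following forms of B\'ezout's inequality (see \cite{HSc}). Let $\dim V\le k$. A hypersurface of degree $\Delta$ cuts $V$ in a set of degree at most $\Delta\deg V$. Any collection of forms of degree at most $\Delta$ cuts $V$ in a set of degree at most $\Delta^k\deg V$. For irreducible $V$, the closure of its image under a rational map given by forms of degree $\Delta$ has degree at most $\Delta^k\deg V$.

A tuple of forms of positive degree \emph{represents} a morphism $\varphi:V\to\PP^M$ if, at each point of $V$, it either vanishes or gives homogeneous coordinates of $\varphi$. Every morphism is represented by a finite system of tuples which do not all vanish at any point. On a product we use bihomogeneous forms of positive degree in both sets of variables.

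Two standard height estimates are needed. The first is the theorem of Manin--Zarhin and Silverman--Tate (\cite{Si83}, \cite[Appendix A]{DGH}), which implies
\begin{equation}\label{ST}
h(y)\le C\left(\hh_\lambda(y)+h(\pi(y))+1\right),\qquad y\in\cA(\Qb).
\end{equation}
The second is Faltings' comparison theorem \cite[Ch.~V, \S4]{FC}. If $S$ is the moduli space of principally polarized abelian varieties of a given dimension with level 3 structure, then
\begin{equation}\label{Fal}
h(s)\le C\max\{1,h(\cA_s)\},\qquad h(\cA_s)\le C(h(s)+1),\qquad s\in S(\Qb).
\end{equation}
By functoriality of heights the second inequality holds in every principally polarized family, and then in every polarized family by Zarhin's trick, recalled below.

\subsection{Multiples of a generic point and Wronskians}

In this subsection and in Proposition \ref{cover} the abelian scheme $\cA\to S$ is defined over $\Qb$. It has relative dimension $g$ and total dimension $N$, and
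$$
\chi=(\chi_0:\dots:\chi_M):\cA\to\PP^M
$$
is a quasi-finite morphism. Put $\nu=(N+1)(4g+2)$.

\begin{prop}\label{dich}
There is an integer $C_0\geq1$ with the following property. Let $Z\subset\cA$ be irreducible and not stationary, let $u=(u_1,\dots,u_m)$ be a transcendence basis of $F=\Qb(Z)$, and let $q\ge1$ be an integer. Then there are $1\le j\le C_0q^\nu$ and a ratio $v\in F$ of two coordinates of $\chi(jP_Z)$ such that no non-zero polynomial over $\Qb$ of degree at most $q$ vanishes at $(u,v)$.
\end{prop}

\pf The statement concerns only the generic point of $Z$. Let $s\in S(F)$ be its image. After a finite stratification of $S$ we may assume that $S$ is smooth, affine and irreducible, and that the vector bundles occurring below are trivial.

\smallskip

{\it Step 1: a derivation.} Choose $\theta_1,\dots,\theta_m\in\Qb$ linearly independent over $\Q$ and put $\partial=\sum\theta_iu_i\,\partial/\partial u_i$. The monomials in $u$ are eigenvectors of $\partial$ with distinct eigenvalues. Hence the field of constants of $\partial$ in $\Qb(u)$ is $\Qb$, and the same holds in the finite extension $F$. Elements of $F$ are therefore linearly dependent over $\Qb$ if and only if their Wronskian with respect to $\partial$ vanishes.

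\smallskip

{\it Step 2: a group of dimension $2g+1$.} Let $\cE\to\cA$ be the universal vector extension. It is a smooth commutative quasi-projective group scheme over $S$ of relative dimension $2g$. It carries an algebraic connection over $S$ compatible with the group law (\cite{MM}; see also \cite{Bo}). Let $\xi_i$ be the horizontal lifts of a basis of vector fields on $S$, and let $\eta_1,\dots,\eta_{2g}$ be a basis of invariant vertical vector fields. Together they form a frame of the tangent bundle of $\cE$.

For $x\in\cE_s(F)$ the rule $f\mapsto\partial(f(x))$ is a tangent vector at $x$. Thus
\begin{equation}\label{logder}
\partial(f(x))=\sum_i\alpha_i\,(\xi_if)(x)+\sum_l\ell_l(x)\,(\eta_lf)(x)
\end{equation}
for all functions $f$ over $\Qb$ regular at $x$. The coefficients $\alpha_i\in F$ depend only on $s$. Compatibility of the connection with addition means that each $\ell_l:\cE_s(F)\to F$ is a homomorphism.

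As $\cE\to\cA$ is a torsor under a vector group, $P_Z$ lifts to a point $\tilde P\in\cE_s(F)$. Put $\cG=\cE\times\mathbb G_a$, denote by $J$ the coordinate on $\mathbb G_a$, and let
$$
\gamma=(\tilde P,1)\in\cG_s(F).
$$
For an affine open set $U\subset\cG$ define a derivation of $F\otimes_{\Qb}\cO(U)$ by
$$
\cD=\partial+\sum_i\alpha_i\xi_i+J\sum_l\ell_l(\tilde P)\,\eta_l .
$$
Here $\partial$ acts on the first factor, and the vector fields act on the second and annihilate $J$. We have $\ell_l(j\tilde P)=j\ell_l(\tilde P)$ and $J(j\gamma)=j$. So \eqref{logder} gives
\begin{equation}\label{flow}
\partial\left(f(j\gamma)\right)=(\cD f)(j\gamma)
\end{equation}
for all $f\in F\otimes\cO(U)$ and all integers $j$ with $j\gamma\in U$.

\smallskip

{\it Step 3: the Wronskians.} Fix an immersion of $\cG$ into a projective space, and regard $\chi$ as a map on $\cG$. Cover $\cG$ by finitely many sets $U\subset\cG$, each the complement of a hypersurface $\{p_U=0\}$ in the projective closure of $\cG$, and such that some coordinate $\chi_{b(U)}$ does not vanish on $U$. These choices do not depend on $Z$ or $q$.

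Say that an element of $F\otimes\cO(U)$ has order at most $k$ if it equals $p/p_U^k$, where $p$ is a form of degree $k\deg p_U$ with coefficients in $F$. The elements of order at most one generate the algebra. Hence $\cD$ raises orders by at most $C$, where $C$ does not depend on the scalars $\alpha_i$, $\ell_l(\tilde P)$.

Let $R=\binom{q+m+1}{m+1}$, so that $q\le R\le Cq^{N+1}$. For each $U$ and each $b$ put $v_{U,b}=\chi_b/\chi_{b(U)}$. Let $W_{U,b}\in F\otimes\cO(U)$ be the Wronskian, with respect to $\cD$, of the $R$ monomials of degree at most $q$ in $u_1,\dots,u_m,v_{U,b}$. The $u_i$ are scalars, so each entry has order at most $CR$, and $W_{U,b}$ has order at most $CR^2$.

Let $V$ be the set of points $x$ of the group $G=\cG_s\otimes_F\overline F$ such that $W_{U,b}(x)=0$ for every $b$ and every $U$ containing $x$. It is cut out in $G$ by the numerators of the $W_{U,b}$, each multiplied by $p_U$. These are forms of degree at most $\Delta=CR^2$. By \eqref{flow} and Step 1,
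\begin{equation}\label{crit}
j\gamma\in V\iff
\begin{array}{l}
\text{for all $U\ni j\gamma$ and all $b$, some non-zero polynomial}\\
\text{over $\Qb$ of degree at most $q$ vanishes at $(u,v_{U,b}(j\gamma))$.}
\end{array}
\end{equation}

\smallskip

{\it Step 4: conclusion.} The group $G$ has dimension $2g+1$. Its degree and the degrees of the forms representing its addition are at most $C$, since it is a fibre of the fixed group scheme $\cG$. Lemma \ref{zero} of the Appendix therefore applies with an integer
$$
n\le C\Delta^{2g+1}\le C_0q^\nu .
$$
Suppose that the Proposition fails with this $C_0$. Then $\gamma,2\gamma,\dots,n\gamma\in V$ by \eqref{crit}. By Lemma \ref{zero}, $j\gamma\in V$ for infinitely many $j$.

Consider the height on the finite extension $F$ of $\Qb(u)$ defined by the prime divisors of $\PP^m$. If $(u,v)$ is a zero of a non-zero polynomial of degree at most $q$, then $v$ has height at most $q$ by Gauss' lemma. So, by \eqref{crit}, the point $\chi(jP_Z)$ has height at most $Mq$ for infinitely many $j$. The restriction of $\chi$ to $A_Z$ is finite, so this is a height on $A_Z$ attached to an ample line bundle.

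By the Lang--N\'eron theorem \cite[Ch.~6, \S5]{La83}, a set of bounded height in $A_Z(F)$ lies in finitely many cosets of $\tau(A_0(\Qb))$, where $(A_0,\tau)$ is the $F/\Qb$-trace of $A_Z$. Two different multiples of $P_Z$ thus lie in one coset. Hence $Z$ is stationary, a contradiction. \epf

\subsection{Auxiliary hypersurfaces. Proof of the Main Lemma}

We use the determinant method in the form given by Castryck, Cluckers, Dittmann and Nguyen, which is polynomial in the degree.

\begin{prop}\label{det}
Let $f\in\Qb[x_0,\dots,x_{m+1}]$ be an irreducible form of degree $\rho\ge2$, where $m\ge1$, and let $X\ge1$. There is a form $\Phi$ of positive degree at most
$$
c_m\,\rho^4\left(X^{2\rho^{-1/m}}+\log X\right)
$$
which is not divisible by $f$ and vanishes at all points of $\{f=0\}\cap\PP^{m+1}(\Q)$ of multiplicative height at most $X$. The constant $c_m$ depends only on $m$.
\end{prop}

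\pf If $f$ is not proportional to a rational form, take for $\Phi$ a Galois conjugate of $f$ which is not proportional to $f$. Otherwise let $f$ be integral and primitive. Then \cite[Theorem 3.1.1]{CCDN} gives a form with the required vanishing, not divisible by $f$, of degree
$$
O_m\left(X^{\frac{m+1}{m\rho^{1/m}}}\,\rho^{4-1/m}\,\frac{b(f)}{\|f\|^{1/(m\rho^{1+1/m})}}+\rho^{1-1/m}\log X+\rho^{4-1/m}\right),
$$
where $b(f)=O(\max\{\rho^{-2}\log\|f\|,1\})$. Since $t^{-a}\log t\le1/a$ for $t\ge1$, the fraction containing $b(f)$ is $O_m(1)$. Multiplying by $x_0$ makes the degree positive. \epf

\begin{prop}\label{cover}
In the setting of Proposition \ref{dich} let $q\ge1$, $n=C_0q^\nu$ and $T\ge1$. Let $\Sigma$ be the set of $y\in\cA(\Qb)$ such that
$$
\chi(jy)\in\PP^M(\Q),\qquad h(\chi(jy))\le T\qquad\text{for } 1\le j\le n .
$$
Then $\Sigma$ lies in a union of stationary subvarieties of total degree at most $(2nT)^C\exp\left(Cq^{-1/N}T\right)$.
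\end{prop}

\pf Let $Z\subset\cA$ be irreducible and not stationary, of dimension $m$. Then $m\ge1$. We will cover $\Sigma\cap Z$ by a proper closed subset of $Z$.

For $j\le n$ the map $y\mapsto\chi(jy)$ is represented by a tuple $\chi^{(j)}$ of forms of degree at most $(2n)^C$ which does not vanish identically on $Z$. Indeed, $jy$ is obtained from $y$ by at most $2\log_2j$ additions. For each addition, and finally for $\chi$, choose from a fixed finite system a representing tuple which does not vanish at the relevant generic point. Each step multiplies the degree by at most $C$.

As $\chi$ is quasi-finite, there are indices $a_0,\dots,a_m$ such that the ratios $u_i=\chi_{a_i}/\chi_{a_0}$ form a transcendence basis of $\Qb(Z)$. Take $j\le n$ and $v=\chi^{(j)}_{b'}/\chi^{(j)}_b$ from Proposition \ref{dich}, and put
$$
\sigma=\left(\chi^{(1)}_{a_0}\chi^{(j)}_b,\ \dots,\ \chi^{(1)}_{a_m}\chi^{(j)}_b,\ \chi^{(1)}_{a_0}\chi^{(j)}_{b'}\right).
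$$
This tuple defines the rational map $(1:u_1:\dots:u_m:v)$ from $Z$ to $\PP^{m+1}$. The closure of its image is an irreducible hypersurface $\{f=0\}$. By the choice of $v$ and by B\'ezout's inequality its degree $\rho$ satisfies
$$
q<\rho\le(2n)^C\deg Z .
$$

Let $y\in\Sigma\cap Z$. Either $\sigma(y)=0$, or $\sigma(y)$ is a rational point of this hypersurface of multiplicative height at most $X=e^{2T}$. Take $\Phi$ from Proposition \ref{det}. In both cases the form $\Phi(\sigma)$ vanishes at $y$, while it does not vanish identically on $Z$. Since $\rho^{-1/m}\le q^{-1/N}$, we obtain
\begin{equation}\label{cut}
\deg\left(Z\cap\{\Phi(\sigma)=0\}\right)\le\Lambda\,(\deg Z)^5,\qquad
\Lambda=(2nT)^C\exp\left(4q^{-1/N}T\right).
\end{equation}

Start now with the list of irreducible components of $\cA$. In one round keep the stationary members of the list and replace every other member $Z$ by the irreducible components of the set in \eqref{cut}. The new list still covers $\Sigma$. If the total degree was $D$, it is now at most $\Lambda D^5$. The largest dimension of a non-stationary member drops in each round, and points are stationary. After $N$ rounds all members are stationary, and the total degree is at most $(\Lambda\deg\cA)^{5^N}$. \epf

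\noindent{\it Proof of the Main Lemma.} It is enough to treat the points of degree exactly $d$, because $\ve^\kappa$ does not decrease when $d$ grows. Let $\iota:\cA\to\PP^{M_0}$ be the fixed immersion, which is defined over $\Q$. We apply Proposition \ref{cover} to the abelian scheme $\cA^d\to S^d$ in its Segre embedding. It has total dimension $dN$ and relative dimension $dg$, so now $\nu=(dN+1)(4dg+2)$ and $\kappa=1/(2\nu dN)$.

View a point of $\PP^{M_0}$ as a linear form up to a scalar, and let $\chi(y_1,\dots,y_d)$ be the product of the linear forms $\iota(y_1),\dots,\iota(y_d)$. By unique factorization $\chi$ is a quasi-finite morphism. It is symmetric and defined over $\Q$, and
$$
h(\chi(y_1,\dots,y_d))\le h(y_1)+\dots+h(y_d)+C .
$$

Let $y$ have degree $d$ and satisfy \eqref{small}. Let $\mathbf y=(y_1,\dots,y_d)$ be the tuple of its conjugates, with $y_1=y$. Then $\chi(j\mathbf y)$ is a rational point for every $j$. We have $\hh_\lambda(jy)=j^2\hh_\lambda(y)$, and $jy$ lies in the same fibre as $y$. So \eqref{ST} gives
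\begin{equation}\label{amp}
h(\chi(j\mathbf y))\le C_1T\qquad\text{whenever } j^2\ve\le1 ,
\end{equation}
with a constant $C_1\geq1$ \emph{independent of $\ve$}.

We may assume $\ve\ge T^{-1/\kappa}$, since increasing $\ve$ to this value enlarges the set \eqref{small} and changes the asserted bound by a constant factor only. If $\ve^{-1/2}<C_0$, then the set \eqref{small} consists of at most $e^{CT}$ points by \eqref{ST}, and there is nothing to prove. Otherwise let $q\ge1$ be the largest integer with $n=C_0q^\nu\le\ve^{-1/2}$. Then
$$
n\le T^{1/(2\kappa)},\qquad q^{-1/(dN)}\le C\ve^{\kappa}.
$$
By \eqref{amp} and Proposition \ref{cover}, all the tuples $\mathbf y$ lie in stationary subvarieties $Z\subset\cA^d$ of total degree at most $(2T)^C\exp(C\ve^\kappa T)$.

Finally replace each $Z$ by the closure $Z_1\subset\cA$ of its first projection. This is a linear projection, so $\deg Z_1\le\deg Z$. The first component of the relation $kP_Z=\tau(P_0)$ shows that $Z_1$ is stationary, because homomorphisms of abelian varieties do not change under an extension of algebraically closed fields. \epf

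\subsection{Stationary subvarieties. Proof of eq.~\eqref{main}}

For $y\in\cA(\Qb)$ let $G_y$ be the Zariski closure of $\Z y$ in the fibre through $y$. If $G_y$ is connected, we call the triple $(G_y,\lambda|_{G_y},y)$ the \emph{core} of $y$.

\begin{lemma}\label{core}
All points of a stationary subvariety $Z$ which have a core have isomorphic cores.
\end{lemma}

\pf Write $kP_Z=\tau(P_0)$. The kernel of $\tau$ is an algebraic subgroup of $A_0$, hence it is defined over $\Qb$. Dividing by it we make $\tau$ injective. Replacing $k$ and $P_0$ by multiples, and $A_0$ by an abelian subvariety, we may also assume that $\Z P_0$ is dense in $A_0$.

Let $Z'\to Z$ be the normalization of $Z$ in a finite extension of $\Qb(Z)$ over which $\tau$ is defined. Denote by $P$ the tautological section of the pull-back $\cA'$ of $\cA$ to $Z'$. As $Z'$ is normal, $\tau$ extends to a homomorphism $A_0\times Z'\to\cA'$ \cite[Ch.~I, 2.7]{FC}, and $kP=\tau(P_0)$ everywhere. The torsion subschemes are finite \'etale over the connected base $Z'$. So each $\tau_z$ is injective on torsion points, and therefore injective. By rigidity the polarization $\lambda_0=\tau_z^*\lambda$ of $A_0$ does not depend on $z\in Z'(\Qb)$.

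Suppose that $y=P(z)$ has a core. Then $G_y=kG_y$ is the closure of $\Z ky$, that is, $G_y=\tau_z(A_0)$. Thus $y=\tau_z(P_1)$ with $P_1\in A_0(\Qb)$ and $kP_1=P_0$. The section $P-\tau(P_1)$ is killed by $k$ and vanishes at $z$, so it is zero. Consequently the core of every point of $Z$ is isomorphic to $(A_0,\lambda_0,P_1)$. \epf

\noindent{\it Proof of the Main Theorem.} Let $(A,\lambda,P)$ be a triple counted by $\mathcal N_{g,d}(T,\ve)$, defined over a field $K$ of degree at most $d$. We recall Zarhin's trick \cite{Za}. Choose $a\ge1$ such that $a+1$ kills $\ker\lambda$. Writing $a$ as a sum of four squares, we get an integer $4\times4$ matrix $\alpha$ with $\alpha^t\alpha=a$. On $A^\sharp=A^4\times(A^\vee)^4$ put
$$
\mu=\begin{pmatrix}\lambda&\alpha\\ \alpha^t&(a+1)\lambda^{-1}\end{pmatrix}.
$$
The pull-back of $\mu$ under the isogeny $A^4\times A^4\to A^\sharp$, $(x,x')\mapsto(x-\alpha x',\lambda x')$, is the product polarization. Comparing degrees, we see that $\mu$ is a principal polarization. Its restriction to the first factor $A\subset A^\sharp$ is $\lambda$. Also $h(A^\sharp)=8h(A)$, since $h(A^\vee)=h(A)$ by \cite{Ra}.

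Let $\cA\to S$ be the universal principally polarized abelian scheme of relative dimension $8g$ with level 3 structure, over $\Q$. A basis of $A^\sharp[3]$ turns $(A^\sharp,\mu,P)$ into a point $y\in\cA(\Qb)$ of degree at most $d'=d\cdot\#GL_{16g}(\Z/3\Z)$. By \eqref{Fal} we have $h(\pi(y))\le CT$, and $\hh_\mu(y)=\hh_\lambda(P)\le\ve T$. Since $P$ is generating, the core of $y$ is $(A,\lambda,P)$.

By the Main Lemma all these points $y$ lie on at most $(2T)^C\exp(C\ve^\kappa T)$ stationary subvarieties, where $C$ and $\kappa$ depend only on $g$ and $d$. By Lemma \ref{core} each of these subvarieties accounts for at most one isomorphism class of triples. \epf

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

A triple with $h(A/K)\le T$ has $h(A)\le T$. If it violates \eqref{LS}, then $\hh_\lambda(P)\le cT$, and part 1) of Corollary \ref{cor1} follows from \eqref{main} with $\ve=c$. For part 2) take $\ve=T^{-\eta}$. An isomorphism between two triples with generating points is unique. If both triples are defined over $K$, it is therefore defined over $K$. This proves Corollary \ref{cor1}.

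For Corollary \ref{cor2} apply the Main Lemma to $\cA\to U$ with $T=\log X$. Let $P\in\cA_t(\Qb)$ be a non-torsion point of degree at most $d$ with $\hh_\lambda(P)\le\ve\log X$. It lies on one of the stationary subvarieties $Z$ given by the Main Lemma. If $Z$ dominated $U$, the homomorphism $\tau$ would be zero, as there is no fixed part. Then $k$ would kill every point of $Z$, including $P$. So the closure of $\pi(Z)$ is a proper subvariety of $\mathbb A^r$. Its degree is at most $C\deg Z$, so it contains at most $C(2X+1)^{r-1}\deg Z$ points of $\Z^r\cap[-X,X]^r$. It remains to sum over $Z$. \epf

\section{Examples}

\subsection{Odd hyperelliptic curves}

Consider the curves
$$
y^2=f(x)=x^{2g+1}+c_2x^{2g-1}+\dots+c_{2g+1},\qquad c_i\in\Z,
$$
with $f$ separable, and put ${\rm Ht}(f)=\max|c_i|^{1/i}$. Call $f$ reduced if there is no prime $p$ with $p^{2i}\mid c_i$ for all $i$. The number of reduced $f$ with ${\rm Ht}(f)\le X$ has order of magnitude $X^{g(2g+3)}$. Laga and Thorne \cite{LT} proved that, for each $\eta>0$, all but $o(X^{g(2g+3)})$ of the Jacobians $J_f$ satisfy
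$$
\hh(P)\ge\left(\tfrac{3g-1}2-\eta\right)\log{\rm Ht}(f)\qquad\text{for all non-zero } P\in J_f(\Q).
$$

The Main Theorem gives a far smaller exceptional set, for a smaller constant and for generating points. We have $h(J_f)\le C\log X$ for $X\geq3$. By the Torelli theorem for hyperelliptic curves, the polarized Jacobian over $\Q$ determines the curve over $\Q$. The curve, with one of its at most $2g+2$ Weierstrass points, determines the reduced polynomial $f$. Hence at most
$$
(2\log X)^C\,X^{C\ve^\kappa}
$$
reduced $f$ with ${\rm Ht}(f)\le X$ admit a generating point $P\in J_f(\Q)$ with $\hh(P)\le\ve\log X$. If $J_f$ is geometrically simple, every non-torsion point is generating.

\subsection{Plane curves}

Consider the smooth plane curves of degree $n\ge4$ with integer coefficients in $[-X,X]$. There are $r=(n+1)(n+2)/2$ coefficients. The monodromy group of this family is Zariski dense in the symplectic group \cite{Be}, so the Jacobian has no fixed part. By Corollary \ref{cor2}, for any $d$ and $\delta>0$ there is $c>0$ such that, for all but $O(X^{r-1+\delta})$ equations, every non-torsion point of degree at most $d$ on the Jacobian has canonical height at least $c\log X$.

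For generating points the exceptional set is smaller. A smooth plane model of degree $n\ge4$ is unique up to a linear change of coordinates. So the equations with a given polarized Jacobian over $\Qb$ form one $GL_3$-orbit. This orbit has dimension $9$ and bounded degree, and it contains $O(X^9)$ integer points of the box. By the Main Theorem only $O(X^{9+\delta})$ equations are exceptional, whatever the value of $n$.

\appendix

\section{Appendix. A zero estimate for a cyclic subgroup}

The following lemma is a simple case of the zero estimates of Masser and W\"ustholz \cite{MW}. We include the proof in order to display the uniformity needed above.

\begin{lemma}\label{zero}
Let $G$ be a commutative algebraic group of dimension $k$ over an algebraically closed field, locally closed in a projective space. Assume that its addition is represented by tuples of forms of degree at most $c_0$ in each set of variables, which do not all vanish at any point of $G\times G$. Let $V\subset G$ be cut out by forms of positive degree at most $\Delta$, and put
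$$
D=(c_0\Delta)^k\deg G,\qquad n=(k+1)D+1 .
$$
If $\gamma\in G$ and $\gamma,2\gamma,\dots,n\gamma\in V$, then $j\gamma\in V$ for all $j$ in an infinite arithmetic progression.
\end{lemma}

\pf Every translate of $V$ is cut out in $G$ by forms of degree at most $c_0\Delta$. For $0\le i\le k+1$ put
$$
V_i=\bigcap_{l=0}^{iD}(V-l\gamma),\qquad \Gamma_i=\{j\gamma\mid 1\le j\le n-iD\}.
$$
Then $\Gamma_i$ is a non-empty subset of $V_i$, and $V_i$ has at most $D$ irreducible components by B\'ezout's inequality. Let $e_i$ be the largest dimension of a component of $V_i$ which meets $\Gamma_i$. We have $k\ge e_0\ge\dots\ge e_{k+1}\ge0$, so $e_i=e_{i+1}$ for some $i$.

Let $Y$ be a component of $V_{i+1}$ of this dimension which contains a point $j_0\gamma\in\Gamma_{i+1}$. For $0\le l\le D$ the translate $Y+l\gamma$ lies in $V_i$, meets $\Gamma_i$ and has dimension $e_i$. It is therefore a component of $V_i$. Two of these $D+1$ translates coincide, so $Y+l\gamma=Y$ for some $l\geq1$. Hence $j\gamma\in Y\subset V$ for all $j\equiv j_0\pmod l$. \epf

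\end{document}
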